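\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\D}{\mathbb D}
\newcommand{\WW}{\mathbb W}
\newcommand{\K}{\mathcal K}
\newcommand{\C}{\mathcal C}
\newcommand{\HH}{\mathcal H}
\newcommand{\G}{\mathcal G}
\newcommand{\RR}{\mathcal R}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\hm}{\hat\mu_n}
\newcommand{\dto}{\overset{d}{\to}}

\title{On Likelihood Ratio Inference in Convex Regression}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
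\maketitle

\begin{abstract}
\noindent We prove a Wilks phenomenon for convex regression with at most three covariates. The likelihood ratio statistics for the value and for the gradient of the regression function at a point have limit laws that do not involve the curvature, the design density or the error distribution. With one covariate this holds at every point of positive curvature, which settles a conjecture of Doss (2019). We also find the limit when several derivatives vanish. With two or three covariates and an arbitrary convex regression function, it holds at all points of nonsingular Hessian outside a set of vanishing measure. The resulting intervals need no tuning and asymptotically cover at exactly the nominal fraction of these points. Under a uniform design, a windowed version of the statistic has the same limit at every prescribed smooth point of nonsingular Hessian. The errors need only a finite variance. The proof recovers the profile likelihood from the response of the unconstrained estimator to local perturbations of the data.
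\end{abstract}

\section{Introduction}
Suppose that $(X_1,Y_1),\dots,(X_n,Y_n)$ are independent observations from the model
\[Y=\mu(X)+\eps,\]
where $X$ takes values in $[0,1]^d$, the error $\eps$ has mean zero and variance $\sigma^2$, and $\mu$ is an unknown \emph{convex} function. Write $\K$ for the class of convex functions $\R^d\to\R$. The least squares estimator (LSE) $\hm$ is any measurably chosen minimizer over $\K$ of
\[\phi_n(\psi)=\sum_{i=1}^n(Y_i-\psi(X_i))^2.\]
To make inferences about $\mu$ at an interior point $x$, we consider
\begin{equation}\label{eq:T}
\begin{aligned}
T_n^{(0)}(x,a)&=\sigma^{-2}\inf\{\phi_n(\psi)-\phi_n(\hm):\psi\in\K,\ \psi(x)=a\},\\
T_n^{(1)}(x,s)&=\sigma^{-2}\inf\{\phi_n(\psi)-\phi_n(\hm):\psi\in\K,\ s\in\partial\psi(x)\}.
\end{aligned}
\end{equation}
For Gaussian errors these are twice the log likelihood ratios for the hypotheses $\mu(x)=a$ and $\nabla\mu(x)=s$. Each is computed from two quadratic programs. The choice $s=0$ tests whether $x$ is a point of minimum. We write $T_n^{(0)}(x)$ and $T_n^{(1)}(x)$ for the statistics at the true values of $a$ and $s$.

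The convex LSE goes back to Hildreth \cite{Hil}. For $d=1$, its consistency was proved in \cite{HP}, its pointwise rate in \cite{Mam}, and its limit law in \cite{GJWa,GJWb}. Ghosal and Sen \cite{GS} treated random designs and points where $\mu''$ vanishes; see also \cite{CW}. These limit laws contain an unknown derivative of $\mu$ of order at least two, so they do not directly give confidence intervals. For monotone functions, Banerjee and Wellner \cite{BW} removed the analogous difficulty by showing that the likelihood ratio statistic has a universal limit. Doss and Wellner \cite{DW} proved such a result for the mode of a log-concave density. Doss \cite{Doss} conjectured that $T_n^{(0)}(x)$ is likewise asymptotically pivotal when $d=1$, and supported this with a partial proof and simulations. As far as we know, the conjecture has remained open.

We find the limit laws of both statistics in \eqref{eq:T} in three settings:
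\begin{itemize}
\item[(a)] $d=1$, and $\mu$ separates from its tangent at $x$ like a power $r>1$ of the distance; the usual case is $r=2$;
\item[(b)] $d\in\{2,3\}$, $\mu$ is an arbitrary bounded convex function, and $x$ ranges over the set where its Hessian exists and is nonsingular;
\item[(c)] $d\in\{2,3\}$, $x$ is a prescribed smooth point, the design is uniform near $x$, and the statistics are computed in a shifted window around $x$.
\end{itemize}
In each setting the limits depend only on $d$ and $r$. Setting (a) contains Doss's conjecture. In (b) the convergence holds in measure with respect to $x$. Consequently, the fraction of points at which the likelihood ratio interval covers $\mu(x)$ tends in probability to the nominal level. In (c) we get asymptotically exact intervals at the prescribed point, and confidence regions for the point of minimum.

For $d=1$, Deng, Han and Sen \cite{DHS} obtained asymptotically exact intervals in a different way, by normalizing $\hm$ with the length of its linear piece. Conservative adaptive intervals and bands were constructed in \cite{CLX,Dum}. For $d\ge2$ the literature on the LSE concerns consistency \cite{SS,LG} and global risk \cite{HW,KGGS,Wang,CZ}, and we know of no distribution theory for \eqref{eq:T}. Coverage averaged over $x$ is a criterion familiar from spline smoothing \cite{Wah}.

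The main obstacle is that \eqref{eq:T} sums contributions from the whole domain. A local limit theorem for the constrained and unconstrained fits does not show that the distant contributions are negligible. We never estimate those contributions. Instead we add a small, compactly supported function $t\gamma$ to the responses. The derivative in $t$ of the optimal value is a \emph{local} functional of the \emph{unconstrained} fit, and its limit can be found by contiguity. Integrating in $t$ gives the limit of the convex conjugate of the profile likelihood. Convex duality then gives the limit of the profile likelihood itself.

Several ingredients are borrowed. The derivative of the optimal value is also used in \cite{Wang}, and convex functions are joined by retaining supporting planes in \cite{CZ}. Our univariate uniqueness proof starts from the integration by parts in \cite{GJWa}. The use of stationarity and of conditionally independent copies is in the spirit of \cite{AW}.

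There are limits to what we prove. For $d=2,3$ the statistics computed from the full sample are tight at every point of nonsingular Hessian, but we do not show that they converge at each individual point. We do not treat $d\ge4$, or points around which $\mu$ is affine.

Section~\ref{s:char} characterizes and localizes the LSE. Section~\ref{s:rate} gives the local rate for all fits that are nearly optimal. Section~\ref{s:dist} contains the limit theorems, and Section~\ref{s:ci} applies them to confidence sets. The remaining proofs are in Appendix~\ref{s:app}.

\section{Characterization and localization of the LSE}\label{s:char}
Throughout, $d\le3$, the function $\mu$ is convex and bounded on $[0,1]^d$, and we assume the following.
\begin{itemize}
\item[(\textbf{A1})] The $\eps_i$ are i.i.d., independent of the design, with mean zero and variance $\sigma^2\in(0,\infty)$.
\item[(\textbf{A2})] The $X_i$ are i.i.d.\ with a density $p$ that is continuous and positive on $[0,1]^d$.
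\end{itemize}
Call $x\in(0,1)^d$ \emph{regular of order} $r>1$ if, for some symmetric positive definite matrix $A$,
\begin{equation}\label{eq:reg}
\mu(x+y)=\mu(x)+\nabla\mu(x)\cdot y+\Theta(Ay)+o(|y|^r),\qquad \Theta(z):=|z|^r/r.
\end{equation}
Order two means that $\mu$ has the nonsingular Hessian $A^2$ at $x$. For $d=1$, the points studied in \cite{GS}, where $\mu^{(2)},\dots,\mu^{(r-1)}$ vanish and $\mu^{(r)}$ does not, are regular of order $r$.

For setting (c), let $V$ be uniform on $[-\frac12,\frac12]^d$ and independent of the data. The \emph{window} is the cube
\begin{equation}\label{eq:win}
x+b_n\big(V+[-1,1]^d\big),\qquad b_n=n^{-1/(d+4)}L_n,\qquad \log n\le L_n=n^{o(1)}.
\end{equation}
Let $\tilde T_n^{(j)}$ be the statistics \eqref{eq:T} computed from the observations in the window. Windows are used only with $r=2$. All the notation below applies to them, with sums restricted to the window. For the full sample we put $b_n=1$.

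Fix a regular point $x$ and define
\[h=\Big(\frac{\sigma^2\det A}{np(x)}\Big)^{1/(d+2r)},\qquad N=\sigma^2h^{-2r},\qquad z_i=h^{-1}A(X_i-x).\]
The \emph{local version} of a function $\psi$ is
\[z\mapsto h^{-r}\{\psi(x+hA^{-1}z)-\mu(x)-\nabla\mu(x)\cdot hA^{-1}z\}.\]
Let $\Theta_n$ and $f_n$ be the local versions of $\mu$ and $\hm$. Then $\Theta_n\to\Theta$ locally uniformly. Put
\[\nu_n(v)=\frac1N\sum_iv(z_i),\qquad \|v\|_n^2=\nu_n(v^2),\qquad W_n(v)=\frac1{\sigma\sqrt N}\sum_i\eps_iv(z_i).\]
The measure $\nu_n$ converges vaguely, in probability, to Lebesgue measure. If $g$ is the local version of $\psi$, then $\phi_n(\psi)/(2\sigma^2)$ differs by a constant from
\[J_n(g)=\tfrac12\|g-\Theta_n\|_n^2-W_n(g-\Theta_n).\]
Set $\Lambda_n(g)=J_n(g)-J_n(f_n)$ for $g\in\K$, and $\Lambda_n=\infty$ off $\K$. Then
\begin{equation}\label{eq:TL}
T_n^{(j)}(x)=2\inf_{\HH_j}\Lambda_n,\qquad \HH_0=\{g:g(0)=0\},\qquad \HH_1=\{g:g\ge g(0)\}.
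\end{equation}
For a continuous compactly supported function $\gamma$, let $f_n^\gamma$ minimize $\Lambda_n(g)-\nu_n(\gamma g)$. It is the local version of the LSE after $h^r\gamma(z_i)$ has been added to each $Y_i$.

\begin{lemma}\label{l:char}
For all $g\in\K$,
\begin{equation}\label{eq:VI}
\nu_n\big((f_n^\gamma-\Theta_n-\gamma)(g-f_n^\gamma)\big)\ge W_n(g-f_n^\gamma).
\end{equation}
Moreover, $\Lambda_n(g)\ge\frac12\|g-f_n\|_n^2$ and $\|f_n^\gamma-f_n\|_n\le\|\gamma\|_n$.
\end{lemma}
\begin{proof}
The vectors $(g(z_i))_i$, $g\in\K$, form a polyhedral cone. The three statements are the usual properties of the Euclidean projection onto it.
\end{proof}

We write $B_R$ for the closed ball of radius $R$ about $0$, and $tQ$ for the dilate of a box or ball $Q$ about its centre. The space $C(\R^d)$ carries the topology of locally uniform convergence. Constants $c,C>0$ may change from line to line. The next lemma supplies local competitors in \eqref{eq:VI}.

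\begin{lemma}\label{l:splice}
For every $\kappa\in(0,\frac12]$ there is $\theta(\kappa)>0$ with the following property. Let $f\in\K$, let $g$ be convex on $B_{2R}$, and suppose that both are within $\theta(\kappa)R^r$ of $\Theta$ on $B_{2R}$. Then there is $S\in\K$ that equals $g$ on $B_{(1-\kappa)R}$, equals $f$ outside $B_{(1+\kappa)R}$, and lies between $f$ and $g$ on $B_{2R}$.
\end{lemma}
We say that $S$ \emph{splices $g$ into $f$} at radius $R$. Unless stated otherwise, $\kappa=\frac12$.

\begin{lemma}\label{l:net}
\begin{enumerate}
\item[(i)] There is $k=k(d)$ such that the following holds for every box $Q$. Divide $2Q$ into $k^d$ congruent boxes. If $g$ is convex on $2Q$ and $|g|\le1$ at some point of each of these boxes, then $|g|\le3$ on $\frac32Q$.
\item[(ii)] For every $\theta>0$ there is $\epsilon>0$ such that the following holds for every $R$. If $g$ is convex on $B_{2R}$ and $|g-\Theta|\le\epsilon R^r$ at some point of each ball of radius $\epsilon R$ inside $B_{2R}$, then $|g-\Theta|\le\theta R^r$ on $B_R$.
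\end{enumerate}
\end{lemma}

For a box or ball $Q$, let $\C(Q)$ consist of the restrictions to $Q$ of convex functions with $|g|\le1$ on $\frac43Q$. This class is compact in the supremum norm.

\begin{lemma}\label{l:noise}
Let $y_i\in Q$ be fixed, and let $\xi_i$ be independent and centred. For $0<\delta\le2$,
\[\E\sup\Big\{\Big(\sum_i\xi_i(g-g')(y_i)\Big)^2:g,g'\in\C(Q),\ \|g-g'\|_\infty\le\delta\Big\}\le C\delta^{2-d/2}\sum_i\E\xi_i^2.\]
The same bound holds for Gaussian white noise on $Q$, with the volume $|Q|$ in place of $\sum_i\E\xi_i^2$.
\end{lemma}
Taking $g'=0$ and $\delta=1$ bounds the supremum over $\C(Q)$ itself.

Let $Q$ now run over the half-open unit lattice cubes, and consider the linear span of the functions $g\one_Q$ with $g\in\C(Q)$. It contains every compactly supported difference of two members of $\K$. Let $\WW$ be the Polish space of linear functionals on this span that are continuous on each $\C(Q)$, with the topology of uniform convergence on each $\C(Q)$. By Lemma~\ref{l:noise} and the Lindeberg theorem,
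\[W_n\dto W\quad\text{in }\WW,\]
where $W$ is standard Gaussian white noise on $\R^d$. We write $W+\gamma$ for the functional $v\mapsto W(v)+\int\gamma v$. By the Cameron--Martin theorem, $W$ and $W+\gamma$ have equivalent laws.

\begin{lemma}\label{l:global}
For the full sample and for the window,
\[\Gamma_n:=\sup_{g\in\K}\frac{|W_n(g)|}{\|g\|_n}=O_p\big((\log n)^{d/2}\big).\]
\end{lemma}

\section{Local rate of convergence}\label{s:rate}
We first describe the possible limits of $f_n$.

\begin{defn}\label{d:sol}
A function $f\in\K$ is a \emph{solution} for $W$ if $f(z)-\Theta(z)=o(|z|^r)$ as $|z|\to\infty$ and
\begin{equation}\label{eq:sol}
\int(f-\Theta)(g-f)\ge W(g-f)
\end{equation}
for every $g\in\K$ that equals $f$ outside a bounded set.
\end{defn}

\begin{thm}\label{t:rate}
Let $x$ be regular of order $r$. The following hold for the full sample and for the window.
\begin{enumerate}
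\item[(i)] The sequence $(W_n,f_n)$ is tight in $\WW\times C(\R^d)$. For every limit point $(W,f)$, the function $f$ is a.s.\ a solution for $W$.
\item[(ii)] The likelihood ratio statistics at the true values are $O_p(1)$.
\item[(iii)] Fix $c>0$. Uniformly over $\psi\in\K$ with $\phi_n(\psi)\le\phi_n(\hm)+c$ and over $s\in\partial\psi(x)$,
\[\psi(x)-\mu(x)=O_p\big(n^{-\frac r{d+2r}}\big),\qquad s-\nabla\mu(x)=O_p\big(n^{-\frac{r-1}{d+2r}}\big).\]
If $\nabla\mu(x)=0$, all minimizers of all such $\psi$ are within $O_p(n^{-1/(d+2r)})$ of $x$.
\end{enumerate}
\end{thm}

\subsection{Proof of Theorem~\ref{t:rate}}
We start from consistency at the largest scale and pass to smaller scales one at a time.

\medskip\noindent\emph{Step} \textbf{I}. Put $L=b_n/h$. In local coordinates the domain has diameter of order $L$, and $\|\Theta_n\|_n=O_p(L^{r+d/2})$. Some member of $\K$ agrees with $\Theta_n$ at the points $z_i$. Using it in \eqref{eq:VI} gives
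\[\|f_n-\Theta_n\|_n^2\le W_n(f_n-\Theta_n)\le\Gamma_n\big(\|f_n-\Theta_n\|_n+2\|\Theta_n\|_n\big).\]
Since $L\ge c\log n$, Lemma~\ref{l:global} yields
\begin{equation}\label{eq:base}
\|f_n-\Theta_n\|_n^2=o_p(L^{d+2r}).
\end{equation}

\medskip\noindent\emph{Step} \textbf{II}. Fix $0<\theta\le2^{-r}\theta(\frac12)$, and let $G(R)$ be the event that $|f_n-\Theta|\le\theta R^r$ on $B_R$. Take $\epsilon\le\theta$ from Lemma~\ref{l:net}(ii). By \eqref{eq:reg} there is $\rho>0$ such that, for $R\le\rho L$, the ball $B_{8R}$ lies in the domain and $|\Theta_n-\Theta|\le\frac12\epsilon R^r$ on it.

The number $N$ grows polynomially in $n$. Chernoff's bound and a union bound over a grid therefore show that, with probability tending to one, every ball of radius at least $\epsilon$ in the domain has $\nu_n$-mass at least $c$ times its volume. On this event, for $1\le R\le\rho L$, Lemma~\ref{l:net}(ii) gives a constant $c_\theta>0$ such that
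\begin{equation}\label{eq:imp}
\nu_n\big((f_n-\Theta_n)^2\one_{B_{2R}}\big)\le c_\theta R^{d+2r}\quad\text{implies}\quad G(R).
\end{equation}
By \eqref{eq:base}, $G(R)$ holds with probability tending to one for the largest power $R$ of $8$ below $\rho L$.

\medskip\noindent\emph{Step} \textbf{III}. Suppose that $G(8R)$ holds, and let $S$ splice $\Theta_n$ into $f_n$ at radius $4R$. The product $(f_n-\Theta_n)(f_n-S)$ is nonnegative, and it equals $(f_n-\Theta_n)^2$ on $B_{2R}$. The functions $f_n$ and $S$ are bounded by $CR^r$ on $B_{8R}$ and agree outside $B_{6R}$. Hence \eqref{eq:VI} gives
\[\nu_n\big((f_n-\Theta_n)^2\one_{B_{2R}}\big)\le W_n(f_n-S)\le CR^r\xi_n(R),\]
where $\xi_n(R)=\sup_{g\in\C(B_{6R})}|W_n(g\one_{B_{6R}})|$. By Lemma~\ref{l:noise}, $\E\xi_n(R)^2\le CR^d$. So $\xi_n(R)\le R^d$ except with probability $CR^{-d}$. In that case \eqref{eq:imp} gives $G(R)$, provided that $R\ge R(\theta)$. By downward induction, for all fixed $R_1\ge R_0\ge R(\theta)$,
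\begin{equation}\label{eq:tight}
\liminf_{n\to\infty}\PP\big(G(8^k)\text{ holds whenever }R_0\le8^k\le R_1\big)\ge1-CR_0^{-d}.
\end{equation}
Locally bounded families of convex functions are relatively compact, so $f_n$ is tight. Letting $R_1\to\infty$, then $R_0\to\infty$, then $\theta\to0$ shows that every limit point satisfies $f-\Theta=o(|z|^r)$ a.s.

\medskip\noindent\emph{Step} \textbf{IV}. By the Skorohod representation, we may assume along a subsequence that a.s.
\begin{equation}\label{eq:as}
W_n\to W,\qquad \nu_n\to\text{Lebesgue measure},\qquad \Theta_n\to\Theta,\qquad f_n\to f.
\end{equation}
Here and below, the samples are regenerated from their conditional laws, so that $\Lambda_n$ is defined on the new probability space. The rest of the argument is deterministic.

\begin{lemma}\label{l:path}
Assume \eqref{eq:as} and $f-\Theta=o(|z|^r)$.
\begin{enumerate}
\item[(i)] The function $f$ is a solution for $W$.
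\item[(ii)] Every sequence $g_n\in\K$ with $\|g_n-f_n\|_n\le M$ is relatively compact. Its limit points satisfy $\int(g-f)^2\le M^2$ and $g-\Theta=o(|z|^r)$.
\item[(iii)] Let $g_n\in\K$ converge to $g$, where $g-\Theta=o(|z|^r)$, and let $j\in\{0,1\}$. There are $g_n'\in\K\cap\HH_j$ such that $\Lambda_n(g_n')-\Lambda_n(g_n)$ is bounded. If $g\in\HH_j$, this difference tends to zero.
\end{enumerate}
\end{lemma}

Part (i) of the lemma completes the proof of part (i) of the theorem. Part (iii) of the lemma with $g_n=f_n$, together with \eqref{eq:TL}, gives part (ii). By Lemma~\ref{l:char} and part (ii) of the lemma, any sequence with $\Lambda_n(g_n)$ bounded is relatively compact and has superlinear limit points. Hence its values at $0$, its subgradients at $0$ and its minimizers stay bounded. This gives part (iii) of the theorem. \qed

\section{Asymptotic distributions}\label{AsympDist}\label{s:dist}
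We begin with the process in terms of which the limits are defined. A random pair is called \emph{stationary} if its law is invariant under simultaneous translations of both components.

\begin{thm}\label{t:proc}
\begin{enumerate}
\item[(i)] Let $d=1$ and $r>1$. Almost surely there is exactly one solution $f$ for $W$.
\item[(ii)] Let $d\le3$ and $r=2$. There is exactly one law of a pair $(W,f)$ such that $W$ is white noise, $f$ is a.s.\ a solution for $W$, and $(W,f-\Theta)$ is stationary.
\end{enumerate}
In both cases $f=F(W)$ a.s.\ for a Borel map $F:\WW\to C(\R^d)$.
\end{thm}

\begin{remark}
For $d=1$, $F(W)$ is, up to scaling, the second derivative of the invelope of \cite{GJWa} when $r=2$, and of the invelope used in \cite{GS} when $r>2$ is even. The proof of existence and uniqueness for $r>2$ is omitted in \cite{GS}. We give one under the growth condition in Definition~\ref{d:sol}.
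\end{remark}

Fix a countable family $\G$ of continuous compactly supported functions that is a vector space over $\mathbb Q$ and is dense in $L^2(\R^d)$. Assume also that a continuous function orthogonal to $\G$ must vanish. The rational span of the tensor hat functions on dyadic grids will do. Define
\begin{equation}\label{eq:Lam}
\Psi(\gamma)=\int_0^1\!\int\gamma\,F(W+t\gamma)\,dz\,dt,\qquad \Lambda(g)=\sup_{\gamma\in\G}\Big\{\int\gamma g-\Psi(\gamma)\Big\},
\end{equation}
and
\begin{equation}\label{eq:D}
\D^{(j)}_{d,r}=2\min_{g\in\HH_j}\Lambda(g),\qquad j=0,1.
\end{equation}
We shall see that these minima are finite and attained. They are functions of $W$ alone, so their laws depend only on $d$, $r$ and $j$.

\begin{thm}[One covariate]\label{t:one}
Let $d=1$, and let $x$ be regular of order $r>1$. Under (\textbf{A1}) and (\textbf{A2}),
\[\big(T_n^{(0)}(x),T_n^{(1)}(x)\big)\dto\big(\D^{(0)}_{1,r},\D^{(1)}_{1,r}\big).\]
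\end{thm}

\begin{remark}\label{r:fixed}
Theorem~\ref{t:one} also holds for deterministic designs that fill $[0,1]$ with spacings between $c/n$ and $C/n$, provided that $\nu_n$ converges vaguely to Lebesgue measure for some value $p(x)>0$. This is the type of design used in \cite{GJWb,Doss}. The proof needs only this convergence and the bounds on the numbers of design points in intervals, and these bounds now hold deterministically. The case $r=2$, $j=0$ is the pivotality conjectured in \cite{Doss}.
\end{remark}

Let $\RR$ be the set of points that are regular of order two. By Alexandrov's theorem, $\mu$ has a Hessian almost everywhere. Thus, up to a null set, $\RR$ is the set where this Hessian is nonsingular.

\begin{thm}[Two or three covariates]\label{t:multi}
Let $d\in\{2,3\}$, and let $\mu$ be any bounded convex function. Under (\textbf{A1}) and (\textbf{A2}), for $j=0,1$,
\[\int_\RR\sup_t\big|\PP(T_n^{(j)}(x)\le t)-\PP(\D^{(j)}_{d,2}\le t)\big|\,dx\to0.\]
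Moreover, for every $t$,
\[\big|\{x\in\RR:T_n^{(j)}(x)\le t\}\big|\to|\RR|\,\PP(\D^{(j)}_{d,2}\le t)\quad\text{in probability}.\]
\end{thm}

\begin{thm}[A prescribed point]\label{t:win}
Let $d\in\{2,3\}$, and assume (\textbf{A1}) and (\textbf{A2}). Let $x$ be regular of order two, with remainder $O(|y|^{2+\beta})$ in \eqref{eq:reg} for some $\beta>0$, and let $p$ be constant near $x$. Then
\[\big(\tilde T_n^{(0)}(x),\tilde T_n^{(1)}(x)\big)\dto\big(\D^{(0)}_{d,2},\D^{(1)}_{d,2}\big).\]
The same holds for the nonrandomized statistics obtained by taking medians over $V$ with the data held fixed.
\end{thm}

\begin{prop}\label{p:cont}
In both cases of Theorem~\ref{t:proc}, the law of $\D^{(j)}_{d,r}$ has no atom in $(0,\infty)$. If $r=2$, it has no atom at $0$ either.
\end{prop}

\subsection{Proofs of the theorems in this section}
In setting (b) we may assume $|\RR|>0$, and we take $x=X_0$, where $X_0$ is uniform on $\RR$ and independent of the data. The constants $C$ and $R(\theta)$ in \eqref{eq:tight} do not depend on $x$. By Fatou's lemma, \eqref{eq:tight} and hence Theorem~\ref{t:rate}(i) remain true for this random point.

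We first identify the limit of the unconstrained fit. We then prove Proposition~\ref{p:transfer}, which converts that limit into a limit for the likelihood ratio.

\subsubsection{Proof of Theorem~\ref{t:proc}(i)}
Existence follows from Theorem~\ref{t:rate}(i). Let $B$ be the two-sided Brownian motion with increments $W$. For a compactly supported difference $v$ of convex functions we have $W(v)=-\int Bv'$. Indeed, the corresponding identity on a unit interval holds a.s.\ on a countable dense subset of $\C(Q)$, and both sides are continuous on $\C(Q)$.

Let $f$ be a solution. Call the points in the support of the measure $f''$ its \emph{knots}. Since $f-\Theta=o(|z|^r)$, for every $\kappa>0$ there is a knot between $z$ and $(1+\kappa)z$ once $|z|$ is large.

Let $G\in C^1(\R)$ satisfy $G'(z)=\int_0^z(f-\Theta)-B(z)+\text{const}$. Then \eqref{eq:sol} says that $\int G\,dm\ge0$ for every compactly supported signed measure $m$ with zero mass, zero first moment and $f''+m\ge0$. Using measures $m$ with a bounded density with respect to $f''$, in both signs, we see that $G$ agrees with an affine function on the knots. Subtract this function from $G$. Next take $m$ to be a small multiple of $\delta_z-\pi$, where $\pi$ is a compactly supported probability measure with mean $z$ and a bounded density with respect to $f''$. This gives $G(z)\ge0$. Thus
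\begin{equation}\label{eq:G}
G\ge0,\qquad G=G'=0\ \text{ at the knots}.
\end{equation}

We now bound $G'$ on a gap $(a,b)\subset[R/2,3R]$ between two knots. Let $l=b-a$, let $\omega$ be the oscillation of $B$ on $[a,b]$, and let $q(z)=(z-a)^2(b-z)^2$. Since $f$ is affine on $[a,b]$, integration by parts and \eqref{eq:G} give
\[0\le24\int_a^bG=\int_a^bq''\,dG'=-\int_a^bq\,\Theta''-\int_a^bq''\,dB.\]
The last term is at most $Cl^2\omega$ in absolute value. The values of $\Theta''$ on $[R/2,3R]$ are comparable, so $l^3\max_{[a,b]}\Theta''\le C\omega$. Hence, on $[a,b]$, the function $G'$ is within $C\omega$ of a quadratic polynomial. The three conditions $G'(a)=G'(b)=\int_a^bG'=0$ force this polynomial to be $O(\omega)$. Therefore $|G'|\le C\omega$ on $[a,b]$.

Let $f_1,f_2$ be two solutions, with functions $G_1,G_2$ as above. Put $w=f_1-f_2$ and $D=G_1-G_2$, so that $D''=w$. The function $H=(D')^2-Dw$ satisfies, in the sense of distributions,
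\[H''=w^2-Dw''=w^2+G_1f_2''+G_2f_1''\ge w^2.\]
In particular $H$ is convex. We have $D\le0$ at the knots of $f_1$ and $D\ge0$ at those of $f_2$. So $D$ has a zero $z_R\in[R,2R]$ for large $R$. For every $\kappa>0$ and all large $R$,
\[H(z_R)=D'(z_R)^2\le C\omega(R,\kappa)^2,\]
where $\omega(R,\kappa)$ is the largest oscillation of $B$ on a subinterval of $[R/2,3R]$ of length $\kappa R$. By Brownian scaling, $\E\omega(R,\kappa)^2/R$ does not depend on $R$, and it tends to zero with $\kappa$. Fatou's lemma gives $\inf_\kappa\liminf_R\omega(R,\kappa)^2/R=0$ a.s. Hence $\liminf_{z\to\infty}H(z)/z\le0$, and the same argument applies at $-\infty$. A convex function with these two properties is constant. Thus $w=0$.

Finally, take a limit point $(W,f)$ from Theorem~\ref{t:rate}. Two copies of $f$ that are conditionally independent given $W$ must coincide. So $f$ is a measurable function of $W$. \qed

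\subsubsection{Proof of Theorem~\ref{t:proc}(ii)}
We use two lemmas. The first compares any two solutions on average. The second produces stationary solutions.

\begin{lemma}\label{l:avg}
Let $r=2$. Almost surely, any two solutions $f_1,f_2$ for $W$ satisfy
\[\int_{B_R}(f_1-f_2)^2=o(R^d).\]
\end{lemma}
\begin{proof}
For a unit lattice cube $Q$ put $\xi_Q=\sup_{g\in\C(Q)}|W(g\one_Q)|$. These variables are i.i.d.\ and square integrable. So a.s.\ the sum of $\xi_Q^2$ over the cubes meeting $B_R$ is at most $CR^d$ for all large $R$.

If $v+\Theta\in\K$ and $z_Q$ is the centre of $Q$, then $v+\Theta(\cdot-z_Q)$ is convex, because $\Theta$ is quadratic. Lemma~\ref{l:net}(i) therefore gives
\begin{equation}\label{eq:cube}
|W(v\one_Q)|\le C\xi_Q\big(1+\|v\|_{L^2(2Q)}\big).
\end{equation}
Let $f$ be a solution, let $u=f-\Theta$, and let $e(R)=\int_{B_R}u^2$. For large $R$, let $S$ splice $\Theta$ into $f$ at radius $2R$. As in Step III above, $e(R)\le W(f-S)$. Since $|S-\Theta|\le|u|$, inequality \eqref{eq:cube} and Young's inequality yield
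\[e(R)\le4^{-d-5}e(4R)+CR^d.\]
We know that $e(R)=O(R^{d+4})$. Iterating gives $e(R)\le CR^d$ for all large $R$.

Now let $u_i=f_i-\Theta$, and fix a small $\kappa$. For large $R$ and $R'\in[R,2R]$, let $S_1$ splice $f_2$ into $f_1$, and let $S_2$ splice $f_1$ into $f_2$, at radius $R'$ with parameter $\kappa$. Add the two inequalities \eqref{eq:sol}:
\[\int u_1(S_1-f_1)+\int u_2(S_2-f_2)\ge W(S_1+S_2-f_1-f_2).\]
On $B_{(1-\kappa)R'}$ the integrand on the left is $-(f_1-f_2)^2$, and the argument of $W$ vanishes. Outside $B_{(1+\kappa)R'}$ both vanish. Since $|S_i-\Theta|\le|u_1|+|u_2|$, we get from \eqref{eq:cube}
\[\int_{B_{R/2}}(f_1-f_2)^2\le C\sum_Q\Big(1+\xi_Q^2+\int_{2Q}(u_1^2+u_2^2)\Big),\]
where the sum is over the cubes that meet the shell $B_{(1+\kappa)R'}\setminus B_{(1-\kappa)R'}$. There are at least $c/\kappa$ radii $R'\in[R,2R]$ for which these families of cubes are disjoint, and the corresponding sums total at most $CR^d$. One of them is therefore at most $C\kappa R^d$. As $\kappa$ is arbitrary, the lemma follows.
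\end{proof}

\begin{lemma}\label{l:stat}
In setting (b) with $x=X_0$, and under the assumptions of Theorem~\ref{t:win}, the pair $(W,f-\Theta)$ is stationary for every limit point $(W,f)$ of $(W_n,f_n)$.
\end{lemma}
\begin{proof}
In setting (b) we use a rescaling that does not depend on $x$. Let $\ell=n^{-1/(d+4)}$ and
\[\bar u_{n,x}(y)=\ell^{-2}(\hm-\mu)(x+\ell y),\qquad \bar W_{n,x}(v)=(n\ell^d)^{-1/2}\sum_i\eps_iv\Big(\frac{X_i-x}\ell\Big).\]
Let $\pi(x)=(A(x),p(x))$, extended by a constant off $\RR$. The triple $(\pi(X_0),\bar W_{n,X_0},\bar u_{n,X_0})$ is tight when its second component is viewed in the Sobolev space $H^{-d}_{\rm loc}$.

Translating the last two components by $y$ amounts to replacing $X_0$ by $X_0+\ell y$. The laws of these two points merge in total variation. Also $\pi(X_0+\ell y)-\pi(X_0)\to0$ in probability, because $\pi$ is measurable. So in any limit $(\pi,\bar W,\bar u)$, the pair $(\bar W,\bar u)$ is stationary given $\pi$. The pair $(W_n,f_n-\Theta_n)$ is obtained from $(\bar W_{n,X_0},\bar u_{n,X_0})$ by a linear change of variables and scalar factors that are continuous functions of $\pi(X_0)$ alone. Hence $(W,f-\Theta)$ is stationary.

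For the window, $\|\Theta_n-\Theta\|_n=O_p(h^\beta L_n^{2+\beta+d/2})=o_p(1)$. Projections are contractions, so replacing $\mu$ by its quadratic Taylor polynomial changes $f_n$ by $o_p(1)$ in $\|\cdot\|_n$. By Lemma~\ref{l:path}(ii) the limit points are unchanged. For a quadratic $\mu$ and a constant $p$, translating $(W_n,f_n-\Theta)$ by a fixed vector has the same effect on its law as shifting $V$ by $O(1/L_n)$. This changes the law of $V$ by $o(1)$ in total variation.
\end{proof}

Existence in Theorem~\ref{t:proc}(ii) follows from Theorem~\ref{t:rate}(i) and Lemma~\ref{l:stat}, applied to $\mu(x)=|x|^2/2$. The proof of the lemma works for $d=1$ as well.

Given two stationary laws, realize $f_1$ and $f_2$ as conditionally independent given a common $W$. Then $f_1-f_2$ is stationary. By Lemma~\ref{l:avg} and bounded convergence,
\[\E\big[(f_1(0)-f_2(0))^2\wedge1\big]=\lim_{R\to\infty}\E\,\frac1{|B_R|}\int_{B_R}(f_1-f_2)^2\wedge1=0.\]
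So $f_1=f_2$ a.s. This proves uniqueness. Taking the two laws equal shows that $f$ is a measurable function of $W$. \qed

\medskip
Combining Theorems~\ref{t:rate} and~\ref{t:proc} with Lemma~\ref{l:stat}, we have shown that in all three settings
\begin{equation}\label{eq:conv}
(W_n,f_n)\dto(W,F(W)).
\end{equation}

\subsubsection{From the estimator to the likelihood ratio}
\begin{prop}\label{p:transfer}
Whenever \eqref{eq:conv} holds,
\[\Big(W_n,\ 2\inf_{\HH_0}\Lambda_n,\ 2\inf_{\HH_1}\Lambda_n\Big)\dto\big(W,\D^{(0)}_{d,r},\D^{(1)}_{d,r}\big).\]
\end{prop}

\begin{proof}
\emph{Step} \textbf{I}. We claim that for each continuous compactly supported $\gamma$,
\begin{equation}\label{eq:pert}
(W_n,f_n^\gamma)\dto(W,F(W+\gamma)).
\end{equation}
Shifting the errors need not give a contiguous law, so we tilt them. Choose a bounded function $\chi$ with $\E\chi(\eps)=0$ and $\E\eps\chi(\eps)=1$. Given the $z_i$, let the $\eps_i'$ be independent, with density $1+\sigma N^{-1/2}\gamma(z_i)\chi$ with respect to the law of $\eps$. This is a density once $N$ is large. In setting (b), where $N$ is random, we do not tilt otherwise.

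The likelihood ratio of the tilted experiment has second moment at most $\exp(C\int\gamma^2)$. Hence its law $\PP'$ satisfies $\PP'(E)\le C\PP(E)^{1/2}$ for all events $E$. Let $W_n'$ and $f_n'$ be the noise functional and the fit for the tilted sample.

Couple $\eps_i'$ maximally with $\eps_i$. Given the $z_i$, the difference $\eps_i'-\eps_i$ has mean $\sigma N^{-1/2}\gamma(z_i)$ and second moment at most $CN^{-1/2}|\gamma(z_i)|$. The functional
\[\Delta_n(v)=W_n'(v)-W_n(v)-\nu_n(\gamma v)\]
involves only points in the support of $\gamma$. By Lemma~\ref{l:noise}, $\Delta_n\to0$ in $\WW$ in probability.

Choose continuous maps $F_k:\WW\to C(\R^d)$ with $F_k(W)\to F(W)$ in probability. By the equivalence of laws, $F_k(W+\gamma)\to F(W+\gamma)$ in probability too. By \eqref{eq:conv}, $f_n-F_k(W_n)$ tends to zero in probability as $n\to\infty$ and then $k\to\infty$. By the bound on $\PP'$, so does $f_n'-F_k(W_n')$. Therefore $(W_n,f_n')\dto(W,F(W+\gamma))$.

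Adding the inequalities \eqref{eq:VI} for $f_n'$ and $f_n^\gamma$ gives
\[\|f_n'-f_n^\gamma\|_n^2\le\Delta_n(f_n'-f_n^\gamma).\]
The sequence $f_n^\gamma$ is tight by Lemmas~\ref{l:char} and~\ref{l:path}(ii). So the right side is $o_p(1)$, and \eqref{eq:pert} follows.

\medskip\noindent\emph{Step} \textbf{II}. The limits in \eqref{eq:pert} are functions of $W$, so the convergence holds jointly over $\gamma\in\G$. We may thus assume that \eqref{eq:as} holds a.s.\ and that $f_n^\gamma\to F(W+\gamma)$ a.s.\ for all $\gamma\in\G$. Fix such an outcome, and put
\[\Psi_n(\gamma)=\max_g\{\nu_n(\gamma g)-\Lambda_n(g)\}.\]
The maximum is attained at $f_n^\gamma$. The convex function $t\mapsto\Psi_n(t\gamma)$ vanishes at $0$ and has derivative $\nu_n(\gamma f_n^{t\gamma})$. This derivative is nondecreasing in $t$ and converges for every rational $t$. Hence
\begin{equation}\label{eq:Psi}
\Psi_n(\gamma)=\int_0^1\nu_n(\gamma f_n^{t\gamma})\,dt\to\Psi(\gamma),\qquad\gamma\in\G.
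\end{equation}
To identify the limit with \eqref{eq:Lam}, apply \eqref{eq:pert} to each real $t$ and use Fubini's theorem. This shows that a.s., for almost every $t$, the integrand in \eqref{eq:Lam} lies between its values at the rationals on either side of $t$.

\medskip\noindent\emph{Step} \textbf{III}. We show that $\Lambda_n$ $\Gamma$-converges to $\Lambda$ on $C(\R^d)$. This means that $\liminf\Lambda_n(g_n)\ge\Lambda(g)$ whenever $g_n\to g$, and that each $g$ is the limit of some $g_n$ with $\Lambda_n(g_n)\to\Lambda(g)$. On a separable metric space every sequence of functions has a $\Gamma$-convergent subsequence \cite[Chapter 8]{DM}. It suffices to show that the limit $\Lambda'$ of any such subsequence equals $\Lambda$.

The function $\Lambda'$ is lower semicontinuous and is infinite off $\K$. It inherits from $\Lambda_n$ the properties $\Lambda'(f)=0$, $\Lambda'(g)\ge\frac12\int(g-f)^2$ and
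\begin{equation}\label{eq:sc}
\Lambda'\Big(\frac{g+g'}2\Big)+\frac18\int(g-g')^2\le\frac{\Lambda'(g)+\Lambda'(g')}2.
\end{equation}
So $\Lambda'$ is convex, and its sublevel sets are compact by Lemma~\ref{l:net}(i). Moreover,
\begin{equation}\label{eq:conj}
\sup_g\Big\{\int\gamma g-\Lambda'(g)\Big\}=\Psi(\gamma),\qquad\gamma\in\G.
\end{equation}
Here ``$\le$'' follows by inserting into the definition of $\Psi_n$ a sequence $g_n\to g$ with $\Lambda_n(g_n)\to\Lambda'(g)$. The inequality ``$\ge$'' follows by applying the liminf inequality to the maximizers $f_n^\gamma$.

Consider the weak topology on $C(\R^d)$ generated by the real span of $\G$. It is Hausdorff, so the compact sublevel sets of $\Lambda'$ are closed in it. By the Fenchel--Moreau theorem, $\Lambda'$ equals its biconjugate for this pairing. The conjugate of $\Lambda'$ is finite and convex, hence continuous on finite-dimensional subspaces. So rational combinations suffice in the biconjugate, and \eqref{eq:conj} gives $\Lambda'=\Lambda$.

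\medskip\noindent\emph{Step} \textbf{IV}. By Lemma~\ref{l:path}(iii), $\inf_{\HH_j}\Lambda_n$ is bounded. By Lemma~\ref{l:path}(ii), near minimizers over $\HH_j$ are relatively compact. Since $\HH_j$ is closed,
\[\inf_{\HH_j}\Lambda\le\liminf_{n\to\infty}\inf_{\HH_j}\Lambda_n<\infty.\]
The infimum on the left is attained at some $g$, which is unique by \eqref{eq:sc}. Choose $g_n\to g$ with $\Lambda_n(g_n)\to\Lambda(g)$. By Lemma~\ref{l:path}(ii), $g-\Theta=o(|z|^r)$. Lemma~\ref{l:path}(iii) then gives $g_n'\in\HH_j$ with $\Lambda_n(g_n')\to\Lambda(g)$. Hence $\inf_{\HH_j}\Lambda_n\to\min_{\HH_j}\Lambda$.
\end{proof}

\subsubsection{Proof of Proposition~\ref{p:cont}}
Write $\D=\D^{(j)}_{d,r}$, and show the dependence on the noise by a subscript. Let $f_W$ and $g_W$ be the unique minimizers of $\Lambda_W$ over $C(\R^d)$ and over $\HH_j$. Thus $f_W=F(W)$. For atoms in $(0,\infty)$ we use a directional argument of the kind in \cite{BH}.

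Fix $\gamma\in\G$ and $t\in\R$. Step III shows that $\Lambda$ is a.s.\ unchanged if $\G$ is enlarged to contain $t\gamma$. As in \eqref{eq:Psi}, we have $\Psi_{W+t\gamma}(\gamma')=\Psi_W(t\gamma+\gamma')-\Psi_W(t\gamma)$. Therefore $\Lambda_{W+t\gamma}(g)=\Lambda_W(g)-t\int\gamma g+\Psi_W(t\gamma)$, and a.s.
\[\tfrac12\D_{W+t\gamma}=m(t):=\min_{g\in\HH_j}\Big\{\Lambda_W(g)-t\int\gamma g\Big\}-\min_g\Big\{\Lambda_W(g)-t\int\gamma g\Big\}.\]
The function $m$ is a difference of finite concave functions. For almost every $t$ its derivative is $\int\gamma(f_{W+t\gamma}-g_{W+t\gamma})$. This derivative vanishes almost everywhere on any level set of $m$.

Fix $c$. By Fubini's theorem, for almost every $t$ the noise $W+t\gamma$ has probability zero of lying in
\[\Big\{w:\D_w=c,\ \int\gamma(f_w-g_w)\ne0\Big\}.\]
By the equivalence of laws, the same is true of $W$. Letting $\gamma$ range over $\G$, we find that $f_W=g_W$ a.s.\ on $\{\D=c\}$. Since $\Lambda_W(f_W)=0$, there is no atom at any $c>0$.

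Now let $r=2$, write $f=f_W$, and suppose that $\PP(\D=0)=\PP(f\in\HH_j)>0$. Consider the set $\{z:f(z)=\Theta(z)\}$ if $j=0$, and the set $\{z:z\in\partial f(z)\}$ if $j=1$. By stationarity, this set has positive measure with positive probability. At almost every point of it, the Alexandrov Hessian of $f$ is the identity. By stationarity again, the event
\[E=\{f(z)=l(z)+\Theta(z)+o(|z|^2)\text{ as }z\to0,\text{ for some affine }l\}\]
has positive probability.

On $E$, the functions $v_\delta(z)=(1-\delta^{-2}(f-l)(\delta z))_+$ converge uniformly to $v=(1-\Theta)_+$ as $\delta\to0$. Let $W^\delta(v)=\delta^{-d/2}W(v(\cdot/\delta))$, which is again a white noise. Using $g=\max(f,l+\delta^2)$ in \eqref{eq:sol} gives $W^\delta(v_\delta)\le O(\delta^{d/2})$. Lemma~\ref{l:noise} then shows that $\PP(E\cap\{W^\delta(v)>1\})\to0$.

On the other hand, $\delta^{-d/2}v(\cdot/\delta)$ has constant norm and tends weakly to zero in $L^2$. So $W^\delta(v)$ is asymptotically independent of $W$, and the same probability tends to $\PP(E)\PP(W(v)>1)>0$. This is a contradiction. \qed

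\subsubsection{Proofs of Theorems~\ref{t:one}, \ref{t:multi} and~\ref{t:win}}
Theorem~\ref{t:one} and the first part of Theorem~\ref{t:win} follow from \eqref{eq:TL}, \eqref{eq:conv} and Proposition~\ref{p:transfer}.

For the medians, take two independent shifts $V$ and $V'$. For large $n$, the two windows have the same $W_n$ on any fixed bounded set. Both statistics converge, jointly with $W_n$, to the same function of $W$. Their difference is therefore $o_p(1)$. Hence the statistic differs by $o_p(1)$ from its conditional median given the data.

For Theorem~\ref{t:multi}, write $W_{n,x}$ for the noise functional at $x$ and $\D=\D^{(j)}_{d,2}$. Choose bounded continuous functions $D_k$ on $\WW$ with $D_k(W)\to\D$ in probability. Proposition~\ref{p:transfer} at $x=X_0$ gives
\[\lim_{k\to\infty}\limsup_{n\to\infty}\int_\RR\E\big[|T_n^{(j)}(x)-D_k(W_{n,x})|\wedge1\big]\,dx=0.\]
For fixed $x\ne x'$ in $\RR$, the pair $(W_{n,x},W_{n,x'})$ converges to two independent white noises. Let $H$ be a bounded Lipschitz function. By dominated convergence, $\int_\RR|\E H(T_n^{(j)}(x))-\E H(\D)|\,dx\to0$. Also, the variance of $\int_\RR H(D_k(W_{n,x}))\,dx$ tends to zero, so
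\[\int_\RR H(T_n^{(j)}(x))\,dx\to|\RR|\,\E H(\D)\quad\text{in probability}.\]
The distribution function of $\D$ is continuous by Proposition~\ref{p:cont}. We may therefore replace $H$ by the indicators of half-lines, uniformly in their endpoints. \qed

\section{Confidence intervals and the point of minimum}\label{s:ci}
Fix $\alpha\in(0,1)$, and let $c_\alpha^{(j)}$ be a $(1-\alpha)$ quantile of $\D^{(j)}_{d,2}$. Define
\[I_n(x)=\{a:T_n^{(0)}(x,a)\le c_\alpha^{(0)}\},\qquad M_n=\{y:T_n^{(1)}(y,0)\le c_\alpha^{(1)}\}.\]
Define $\tilde I_n(x)$ and $\tilde M_n$ in the same way from the windowed statistics. The sets $I_n(x)$ and $\tilde I_n(x)$ are intervals, because the statistics are convex in $a$. In \eqref{eq:T} we may replace $\sigma^2$ by $\phi_n(\hm)/n$, computed from the full sample. This estimator is consistent by the argument that gave \eqref{eq:base}.

\begin{cor}\label{c:ci}
Assume (\textbf{A1}) and (\textbf{A2}).
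\begin{enumerate}
\item[(i)] Let $d=1$ and $x\in\RR$. Then $\PP(\mu(x)\in I_n(x))\to1-\alpha$. If $x$ minimizes $\mu$, then $\PP(x\in M_n)\to1-\alpha$.
\item[(ii)] Let $d\in\{2,3\}$. Then $\PP(\mu(x)\in I_n(x))\to1-\alpha$ in measure on $\RR$, and
\[|\{x\in\RR:\mu(x)\in I_n(x)\}|\to(1-\alpha)|\RR|\quad\text{in probability}.\]
\item[(iii)] Under the assumptions of Theorem~\ref{t:win}, $\PP(\mu(x)\in\tilde I_n(x))\to1-\alpha$. If $x$ minimizes $\mu$, then $\PP(x\in\tilde M_n)\to1-\alpha$.
\item[(iv)] For $d\le3$ and every $x\in\RR$, the intervals $I_n(x)$ and $\tilde I_n(x)$ have length $O_p(n^{-2/(d+4)})$. If $x$ minimizes $\mu$, then $M_n$ has diameter $O_p(n^{-1/(d+4)})$.
\end{enumerate}
\end{cor}
\begin{proof}
Parts (i)--(iii) follow from Theorems~\ref{t:one}--\ref{t:win} and Proposition~\ref{p:cont}. Part (iv) follows from Theorem~\ref{t:rate}(iii).
\end{proof}

\begin{remark}
The critical values have to be computed only once for each dimension. They can be simulated with $\mu(x)=|x|^2/2$, a uniform design and Gaussian errors. For $d=2,3$, the second part of Theorem~\ref{t:multi} shows that the values of the statistic across $x$, in a single large simulated sample, estimate the limit law consistently.
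\end{remark}

\appendix
\section{Proofs}\label{s:app}

\subsection{Proof of Lemma~\ref{l:splice}}
By scaling we may take $R=1$. Let $S$ be the supremum of the supporting planes of $g$ at points of $B_1$ and of the supporting planes of $f$ at points $y$ with $|y|\ge1$. Then $S\in\K$. We have $S\le\max(f,g)$ on $B_2$, $S\ge g$ on $B_1$, and $S\ge f$ outside $B_1$. So $S$ lies between $f$ and $g$ on $B_2$.

Since $\Theta$ is strictly convex, the number
\[\eta=\min\big\{\Theta(y)+\Theta(z)-2\Theta(\tfrac{y+z}2):y,z\in B_2,\ |y-z|\ge\kappa\big\}\]
is positive. Put $\theta=\theta(\kappa)=\eta/7$. If $l$ supports $f$ or $g$ at $y\in B_1$, and $z\in B_2$ satisfies $|y-z|\ge\kappa$, then
\begin{equation}\label{eq:plane}
l(z)=2l(\tfrac{y+z}2)-l(y)\le\Theta(z)-\eta+3\theta\le\min(f(z),g(z))-3\theta.
\end{equation}
Suppose that $l$ supports $g$ at $y\in B_1$. The convex function $f-l$ is at most $2\theta$ at $y$, and at least $3\theta$ on the sphere of radius $1+\kappa$. It is therefore positive outside that sphere. So $S=f$ outside $B_{1+\kappa}$.

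Suppose that $l$ supports $f$ at $y$, where $|y|\ge1$, and let $z\in B_{1-\kappa}$. Let $y'$ be the point where the segment $[z,y]$ meets the unit sphere. By convexity along this segment, $l(z)\le l'(z)$ for some plane $l'$ supporting $f$ at $y'$. By \eqref{eq:plane}, $l'(z)\le g(z)$. So $S=g$ on $B_{1-\kappa}$. \qed

\subsection{Proof of Lemma~\ref{l:net}}
(i) For large $k$, the convex hull of the given points contains $\frac74Q$, so $g\le1$ there. Let $y$ be the given point in a box that contains the centre of $Q$. For $z\in\frac32Q$ we have $2y-z\in\frac74Q$ if $k$ is large. Hence $g(z)\ge2g(y)-g(2y-z)\ge-3$.

(ii) Take $R=1$. For small $\epsilon$, part (i) applied to small cubes bounds $g$ on $B_{3/2}$ by a constant. So $g-\Theta$ is $C$-Lipschitz on $B_{5/4}$, and $|g-\Theta|\le(1+C)\epsilon$ on $B_1$. \qed

\subsection{Proof of Lemma~\ref{l:noise}}
After an affine map, $Q$ is the unit cube or the unit ball, and the members of $\C(Q)$ are uniformly bounded and uniformly Lipschitz. By Bronshtein's theorem \cite{Bro}, such a class of convex functions has metric entropy at most $Ct^{-d/2}$ at scale $t$ in the supremum norm.

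Symmetrize with random signs and condition on the $\xi_i$. The resulting process is sub-Gaussian for the metric $(\sum_i\xi_i^2)^{1/2}\|\cdot\|_\infty$. By Dudley's bound \cite[Section 2.2]{vdVW}, the $L^2$ norm of its modulus of continuity is at most
\[C\Big(\sum_i\xi_i^2\Big)^{1/2}\int_0^\delta t^{-d/4}\,dt.\]
The integral equals $C\delta^{1-d/4}$ because $d\le3$. Now square and take expectations. White noise is sub-Gaussian for $|Q|^{1/2}\|\cdot\|_\infty$, and the same bound applies. \qed

\subsection{Proof of Lemma~\ref{l:global}}
Condition on $V$ and on the number $m\le n$ of observations used, and rescale their domain to $[0,1]^d$. The design density is bounded above and below. We must bound
\[\sup_{g\in\K}\frac{(\sum_i\eps_ig(X_i))^2}{\sum_ig(X_i)^2}.\]
Partition $(0,1)$ into the intervals $[2^{-i-1},2^{-i}]$, $i\ge1$, and their reflections about $\frac12$. Let $Q$ range over the products of $d$ such intervals. The boxes $2Q$ lie in the unit cube and have bounded overlap. By the Cauchy--Schwarz inequality, the supremum is at most $C\sum_QU_Q$, where
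\[U_Q=\sup_{g\in\K}\frac{(\sum_{X_i\in Q}\eps_ig(X_i))^2}{\sum_{X_i\in2Q}g(X_i)^2}\le\sum_{X_i\in Q}\eps_i^2.\]
In particular $\E U_Q\le Cm|Q|$.

Suppose that $m|Q|\ge1$. Except with probability $Ce^{-cm|Q|}$, each of the $k^d$ boxes in Lemma~\ref{l:net}(i) contains at least $cm|Q|$ design points. In that case, on $\frac32Q$,
\[g^2\le\frac C{m|Q|}\sum_{X_i\in2Q}g(X_i)^2.\]
By Lemma~\ref{l:noise}, this event contributes at most $C$ to $\E U_Q$. The complementary event contributes at most $Cm|Q|e^{-cm|Q|/2}\le C$. Hence $\E U_Q\le C\min(1,m|Q|)$ for every $Q$. There are $O(i^{d-1})$ boxes of volume $2^{-i}$, so $\sum_Q\E U_Q\le C(\log n)^d$. \qed

\subsection{Proof of Lemma~\ref{l:path}}
We use the following consequence of \eqref{eq:as}. Suppose that $g_n\to g$ and $g_n'\to g'$ in $\K$, and that $g_n=g_n'$ outside a fixed ball. Then $W_n(g_n'-g_n)\to W(g'-g)$, and
\begin{equation}\label{eq:Jconv}
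\Lambda_n(g_n')-\Lambda_n(g_n)\to\frac12\int\{(g'-\Theta)^2-(g-\Theta)^2\}-W(g'-g).
\end{equation}

(i) Let $g\in\K$ equal $f$ outside a bounded set. Fix $R$ so large that this set lies in $B_{R/2}$ and that $g$ can be spliced into $f_n$ at radius $R$ for all large $n$. The spliced functions $S_n$ converge to $g$, and they equal $f_n$ outside $B_{2R}$. Use $S_n$ in \eqref{eq:VI} and pass to the limit.

(ii) Every fixed box has $\nu_n$-mass bounded below for large $n$. By Lemma~\ref{l:net}(i), the $g_n$ are locally bounded, hence relatively compact. Passing to the limit on large balls gives $\int(g-f)^2\le M^2$. So every ball of radius $\epsilon R$ contains a point where $|g-f|\le CM(\epsilon R)^{-d/2}$. Lemma~\ref{l:net}(ii) now gives $g-\Theta=o(|z|^r)$.

(iii) We construct $g_n'\in\K\cap\HH_j$ with $\|g_n'-g_n\|_\infty\le\delta_n$, where $\delta_n=|g_n(0)|$ if $j=0$ and $\delta_n=g_n(0)-\min g_n$ if $j=1$.
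\begin{itemize}
\item If $j=1$, take $g_n'=\max(g_n,g_n(0))$.
\item If $j=0$ and $g_n(0)\le0$, take $g_n'=\max(g_n,l_n+\delta_n)$, where $l_n$ supports $g_n$ at $0$.
\item If $j=0$ and $g_n(0)>0$, let $g_n'$ be the supremum of the affine minorants $l$ of $g_n$ with $l(0)\le0$.
\end{itemize}
The limit $g$ is superlinear. Hence $\delta_n$ is bounded, and $\delta_n\to0$ if $g\in\HH_j$. For the same reason, in the first two cases $g_n'=g_n$ outside a fixed ball for large $n$.

In the third case, a plane $l$ supporting $g_n$ at $z$ satisfies $l(0)\le2g_n(z/2)-g_n(z)$. For large $n$ this is negative on a large fixed sphere. By convexity along rays, $l(0)<0$ also when $z$ lies outside that sphere. So again $g_n'=g_n$ outside a fixed ball. Both claims now follow by applying \eqref{eq:Jconv} along subsequences on which $g_n'$ converges. \qed

\end{document}
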